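\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\newcommand{\subs}[1]{\medskip\refstepcounter{equation}\noindent{\bf(\theequation)\quad #1.}\ }

\newcommand{\g}{\mathfrak g}
\newcommand{\be}{\mathfrak b}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\AD}{\mathfrak{Ad}}
\newcommand{\ap}{\alpha}
\newcommand{\lb}{\lambda}
\newcommand{\esi}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\ce}{\mathcal E}
\newcommand{\cn}{\mathcal N}
\newcommand{\cs}{\mathcal S}
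\newcommand{\HW}{\widehat W}
\newcommand{\HN}{\widehat N}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\hot}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}

\title[]{{\sf ad}-nilpotent ideals of a Borel subalgebra:\\ dimension and $q,t$-Catalan polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The purpose of this article is to show that the $q,t$-Catalan polynomial of any simple Lie algebra is a generating function for its {\sf ad}-nilpotent ideals. Let $\g$ be a complex simple Lie algebra of rank $p$, with Weyl group $W$, Coxeter number $h$, exponents $e_1,\dots,e_p$, and $N$ positive roots. Fix a Borel subalgebra $\be$, and write $\AD$ for the set of ideals of $\be$ lying in $[\be,\be]$. Cellini and Papi \cite{CP1,CP2} parametrized $\AD$ by certain elements of the affine Weyl group and proved that $\#\AD=\prod_i(h+e_i+1)/(e_i+1)$. Panyushev \cite{Pa} showed how to read off the generators of an ideal from the corresponding element.

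The same product occurs in invariant theory. Let $W$ act diagonally on the polynomial ring $R=\C[x,y]$ in two sets of $p$ variables. Proving conjectures of Haiman \cite{H1}, Gordon \cite{Go} constructed a canonical bigraded quotient $R_W$ of the ring of diagonal coinvariants $R/(R^W_+)$, of dimension $(h+1)^p$. The Hilbert series of the sign component of $R_W$ is the {\it $q,t$-Catalan polynomial\/} $\Cat_\g(q,t)$, and $\Cat_\g(1,1)=\#\AD$. For $\mathfrak{sl}_n$, it follows from \cite{GHm,H2} that
\begin{equation}\label{area}
 \Cat_\g(1,t)=\sum_{I\in\AD}t^{\,N-\dim I},
\end{equation}
and a second statistic, accounting for $q$, is provided by \cite{GHg}. For general $\g$, the conjecture that \eqref{area} holds is stated by Stump \cite{St}, see also \cite{CS}. (He works with the sign component of the whole coinvariant ring, and conjectures separately that it agrees with Gordon's.) He proved it for dihedral groups and tested it in small rank. Type $B$ has recently been studied by Oblomkov \cite{Ob}. We prove \eqref{area} for all $\g$, and extend it to a formula in both variables. No case-by-case arguments are used.

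In Section~\ref{operators}, we attach to each ideal $I$ an operator $b_I$ on polynomials. It is an explicit product of affine divided differences and linear factors, and has degree $-\dim I$. In Section~\ref{gordon}, these operators are shown to give a basis of the sign component of $R_W$. This yields \eqref{area}. It also shows that the Hilbert series of the whole ring $R_W$ at $q=1$ counts the regions of the Shi arrangement by their distance from the fundamental alcove (Theorem~\ref{main1}).

In Section~\ref{diagonal}, we obtain an elementary description of $\Cat_\g(q,t)$. It counts the alternating minimal generators of the ideal $\bigcap_{\ap>0}(x_\ap,y_\ap)\subset R$. The symbolic powers of this ideal give polynomials $\Cat^{(m)}_\g(q,t)$ for all $m\ge1$, and we prove that they have both specializations, $q=1$ and $t=q^{-1}$, that are required of $q,t$-Fuss--Catalan polynomials in \cite{St}.

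Section~\ref{second} deals with the second variable. List the ideals in order of decreasing dimension. Let $\nu(I)$ be the least degree of a $W$-invariant polynomial $g$ such that $b_Ig$ does not vanish at the point $\rho^\vee/h$, while $b_{I'}g$ does for all earlier ideals $I'$. Then (Theorem~\ref{main3})
\[
 \Cat_\g(q,t)=\sum_{I\in\AD}q^{\,\nu(I)-\dim I}\,t^{\,N-\dim I}.
\]
In Section~\ref{character}, we decompose $R_W$, as a $W$-module graded by the degree in $y$, into summands indexed by $\AD$ (Theorem~\ref{main4}). The generators of ideals play the main role here, and their heights give the graded multiplicities of all exterior powers of the reflection representation (Theorem~\ref{hooks}). Section~\ref{towards} discusses what remains open.

The closest earlier work concerns affine Springer fibres. Boixeda Alvarez and Losev \cite{BL}, building on \cite{BBSV}, found the dimension and the ungraded $W$-structure of a space of coinvariants in the homology of certain unramified fibres, and Kivinen \cite{Ki} related such homology to symbolic powers. The value $\Cat_\g^{(m)}(1,1)$ should be credited to these papers. Our bimodule $\cb$ is an algebraic counterpart of the one in \cite{BL}, and the reduction to a simplex in Proposition~\ref{exist}(d) follows the idea of the upper bound in \cite{BBSV,BL}. Oblomkov and Yun \cite{OY} realized the module underlying $R_W$ in the cohomology of an elliptic fibre, and Carlsson and Oblomkov \cite{CO} related affine Schubert classes to diagonal coinvariants in type $A$. Defining operators by vanishing conditions on their coefficients goes back to \cite{GKV}, and the use of straight paths is borrowed from Webster's treatment of Coulomb branches \cite{We}. Our proofs use no geometry.

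\section{Preliminaries on ideals and coinvariants}\label{prelim}

\subs{Main notation}
The root system $\Delta$ spans a Euclidean space $V$. We write $\Delta^+$ for the positive roots, $\ap_1,\dots,\ap_p$ for the simple roots, $\theta$ for the highest root, $Q^\vee$ for the coroot lattice, and $\rho^\vee$ for the half-sum of positive coroots. A vector $\eta\in V$ is identified with the linear function $(\eta,\cdot)$.

$S$ is the algebra of complex polynomial functions on $V$, $S_+$ is its augmentation ideal, $K$ is its field of fractions, and $\pi=\prod_{\ap\in\Delta^+}\ap$.

An affine root $\beta=\ap+j\delta$ $(\ap\in\Delta,\ j\in\Z)$ is regarded as the function $\ap+j$ on $V$, with linear part $\bar\beta=\ap$. It is positive if it is positive on the fundamental alcove $\ca$. The affine simple roots are $\ap_0=\delta-\theta,\ap_1,\dots,\ap_p$, and $s_0,\dots,s_p$ are the corresponding reflections.

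$\HW=Q^\vee\rtimes W$ acts on $V$, with $t_\lb$ the translation by $\lb$, and hence on $K$. It carries the Bruhat order. The set $\HN(w)=\{\gamma>0\mid w\gamma<0\}$ labels the hyperplanes separating $\ca$ from $w^{-1}\ca$. The set of minimal representatives of $\HW/W$ is $\HW^0=\{w\mid w(\Delta^+)>0\}$. We order $Q^\vee$ by means of the bijection $\HW^0\to Q^\vee$, $w\mapsto w(0)$. If $w\in\HW^0$, then all elements of $\HN(w)$ are of the form $j\delta-\ap$ with $\ap\in\Delta^+$ and $j\ge1$.

Throughout, $m\ge1$ is an integer, and
\[
 c=1/h,\qquad k=m+c,\qquad \xi=\rho^\vee/h\in\ca .
\]
An affine root takes the value $c$ at $\xi$ if and only if it is simple.

\subs{Ideals and Shi regions}\label{ideals}
Put $\Psi_j=\{\beta\mid \beta+j\delta>0\}$ and $\Sh=\Psi_0\cap(-\Psi_m)$. The zero sets of the roots in $\Sh$ are the hyperplanes $\ap=j$ $(\ap\in\Delta^+,\ -m<j\le m)$, which form the {\it $m$-Shi arrangement}. Set
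\[
 n(w)=\#(\HN(w)\cap\Sh),\qquad \cs=\{w\in\HW\mid w^{-1}\ap_i\in\Psi_m,\ 0\le i\le p\},\qquad \cs^0=\cs\cap\HW^0 .
\]
Thus $n(w)\le mN$ is the number of Shi hyperplanes separating $\ca$ from $w^{-1}\ca$. We have $w\in\cs$ if and only if $w\ca$ lies in the simplex $\{\ap_i>-m,\ 0\le i\le p\}$. This simplex is homothetic to $\ca$ with ratio $mh+1$, so $\#\cs=(mh+1)^p$.

Sending $w$ to the region containing $w^{-1}\ca$ is a bijection from $\cs^0$ onto the set of dominant regions of the $m$-Shi arrangement \cite{At}. If $m=1$, it is also a bijection from $\cs$ onto the set of all regions \cite{Shi}.

We identify an ideal with its set of roots. Every $w\in\HW^0$ defines an ideal $I_w=\{\ap\in\Delta^+\mid w(\delta-\ap)<0\}$. For $m=1$, the elements of $\cs^0$ are called {\it admissible\/}. The map $w\mapsto I_w$ is a bijection from them onto $\AD$ \cite{CP1}, and $n(w)=\dim I_w$. Let $\Gamma(I)$ be the set of generators, i.e., minimal roots, of $I$. By \cite[Theorem 2.2]{Pa}, for admissible $w$,
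\begin{equation}\label{gens}
 \Gamma(I_w)=\{\gamma\in\Delta^+\mid w(\gamma-\delta)\text{ is an affine simple root}\}.
\end{equation}

\subs{Gordon's ring}\label{gring}
Let $R=\C[x,y]$ have generators $x_\eta,y_\eta$, linear in $\eta\in V$. In Hilbert series, $q$ and $t$ record the degrees in $x$ and $y$. The rational Cherednik algebra $A$ is the algebra of operators on $\C[x]$ generated by $W$, the $x_\eta$, and the Dunkl operators
\[
 y_\eta=\partial_\eta-k\sum_{\ap\in\Delta^+}\frac{(\ap^\vee,\eta)}{x_{\ap^\vee}}(1-s_\ap),
 \qquad\text{where }\partial_\eta x_\lb=(\eta,\lb).
\]
It is filtered by the order in the $y_\eta$, and $\gr A=R\rtimes W$. The module $\C[x]$ has a unique simple graded quotient $L=\bigoplus_{j\ge0}L_j$. By \cite{BEG,Go},
\begin{equation}\label{beg}
 \dim L=(mh+1)^p,\qquad \sum_j\dim L_j^W\,q^j=\prod_{i=1}^p\frac{1-q^{mh+e_i+1}}{1-q^{e_i+1}} .
\end{equation}
In orthonormal coordinates, $\mathsf e=\frac12\sum x_i^2$, $\mathsf h=\frac12\sum(x_iy_i+y_ix_i)$, $\mathsf f=-\frac12\sum y_i^2$ form an $\mathfrak{sl}_2$-triple commuting with $W$, and $\mathsf h$ acts on $L_j$ by $j-mN$.

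If $m=1$, the sign representation occurs in $L$ exactly once \cite{Go}. Let $\mathbf v$ span it, and filter $L$ by the subspaces $A^{\le d}\mathbf v$. Then $R_W$ is the quotient of $R$ by the annihilator of $\mathbf v\in\gr L$, so that $\gr L=R_W\otimes\sgn$. As $\mathbf v$ is homogeneous, this annihilator is bigraded, and filtering $A$ by total degree leads to the same ring.

\section{The operators attached to {\sf ad}-nilpotent ideals}\label{operators}

We work with finite sums $f=\sum_w f_w\,w\in K\rtimes\HW$, viewed as operators on $K$. The degree of a rational function is the degree of its numerator minus that of its denominator, and $\deg f=\max_w\deg f_w$. Keeping the leading forms of the coefficients of maximal degree, we get the {\it symbol\/} $[f]$. Translations act trivially on leading forms, so symbols multiply in the algebra $K[Q^\vee]\rtimes W$, where we write $e^\lb$ for $t_\lb$. For a subspace $X$, the span of the symbols of its elements is denoted by $\gr X$.

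The {\it nil-Hecke ring\/} is generated by $S$ and the operators $\partial_i=\ap_i^{-1}(1-s_i)$, $0\le i\le p$. It preserves $S$. Recall from \cite{KK} that the products $\partial_w$ along reduced words are well defined and form its basis as a left $S$-module. The operator $\partial_w$ is supported on $\{u\le w\}$, and its coefficient at $w$ is $\pm\prod_{\beta\in\Psi_0\setminus w\Psi_0}\beta^{-1}$. All its coefficients lie in the ring $S'$ obtained from $S$ by inverting the affine roots.

Let $\Phi,\Phi'$ be sets of affine roots that differ from $\Psi_0$ in finitely many elements. Put
\[
 P(\Phi,\Phi')=\prod_{\beta\in\Phi\setminus\Phi'}(\beta-c),
\]
and let $\cb(\Phi,\Phi')$ consist of all $f$ in the nil-Hecke ring such that $f_w\in P(\Phi,w\Phi')S'$ for every $w$. Since $\Phi\setminus uv\Phi''$ is contained in the union of $\Phi\setminus u\Phi'$ and $u(\Phi'\setminus v\Phi'')$, we have
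\begin{equation}\label{mult}
 \cb(\Phi,\Phi')\,\cb(\Phi',\Phi'')\subset\cb(\Phi,\Phi'').
\end{equation}

For $a\in\C$, the operators
\[
 \sigma_i^a=s_i+a\,\partial_i=\frac a{\ap_i}+\frac{\ap_i-a}{\ap_i}\,s_i\qquad(0\le i\le p)
\]
satisfy the Coxeter relations of $\HW$, and $\sigma^a_ig-s_i(g)\sigma^a_i=a\,\partial_i(g)$ for $g\in S$. These are defining relations of the algebra $H_a$ generated by $S$ and the $\sigma_i^a$, the trigonometric Cherednik algebra \cite{Ch1,Op}. The element $\sigma_w^a$ has degree $0$ and symbol $w$. Hence
\[
 \gr H_a=\tilde R\rtimes W,\qquad\text{where }\ \tilde R=S[Q^\vee].
\]
The average $\Sigma_a$ of the $\sigma_v^a$, $v\in W$, is a projection of $S$ onto $S^W$. Because $\Psi_j\setminus s_i\Psi_j=\{\ap_i-j\delta\}$, we have $H_{c+j}\subset\cb(\Psi_j,\Psi_j)$. Therefore
\[
 \cb:=\cb(\Psi_0,\Psi_m)
\]
is an $(H_c,H_k)$-bimodule. On $S^W$, an operator $f$ acts in the same way as $f^\natural=\sum_wf_w\,t_{w(0)}$, whose support we regard as a subset of $Q^\vee$. Finally, put
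\[
 p_w=P(\Psi_0,w\Psi_m)\prod_{\beta\in\Psi_0\setminus w\Psi_0}\beta^{-1}.
\]
Substituting $\beta=-w\gamma$, we find that
\begin{equation}\label{lead}
 \deg p_w=-n(w),\qquad [p_w]=\pm\prod_{\gamma\in\HN(w)\cap\Sh}(\overline{w\gamma})^{-1}.
\end{equation}

\begin{lem}\label{divis}
Let $f\in\cb$.

{\sf (i)} If $w$ is maximal in the support of $f$, then $f_w\in Sp_w$.

{\sf (ii)} If $w\in\HW^0$ and $w(0)$ is maximal in the support of $f^\natural$, then the coefficient of $f^\natural$ at $w(0)$ lies in $Sp_w$.
\end{lem}
\begin{proof}
(i) Expanding $f$ in the basis $\{\partial_u\}$, we see that $f_w\prod_{\beta\in\Psi_0\setminus w\Psi_0}\beta$ is a polynomial. It is divisible by $P(\Psi_0,w\Psi_m)$ in $S'$. As $c\notin\Z$, no factor $\beta-c$ is proportional to an affine root, so it is divisible in $S$ as well.

(ii) We have $\partial_u^\natural=0$ for $u\notin\HW^0$, while for $u\in\HW^0$ the operators $\partial_u^\natural$ and $\partial_u$ have the same top coefficient. So the argument of (i) applies, once we know that $P(\Psi_0,w\Psi_m)$ divides $f_{wv}$ in $S'$ for all $v\in W$. Let $\beta\in\Psi_0\setminus w\Psi_m$. Then $-w^{-1}\beta\in\HN(w)$, whence $w^{-1}\beta=\ap-j\delta$ with $\ap\in\Delta^+$ and $j>m$. Therefore $v^{-1}w^{-1}\beta\notin\Psi_m$, i.e., $\beta\in\Psi_0\setminus wv\Psi_m$.
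\end{proof}

The main point is that this bound is attained by an operator of the smallest possible degree.

\begin{prop}\label{exist}
There are elements $b_w\in\cb$ $(w\in\HW)$ such that

{\sf (a)} $b_w$ is supported on $\{u\le w\}$;

{\sf (b)} its coefficient at $w$ is a nonzero constant multiple of $p_w$;

{\sf (c)} $\deg b_w=-n(w)$;

{\sf (d)} if $w\notin\cs$, then $b_w=\sigma^c_i\,b_{s_iw}$ for some $i$ with $s_iw<w$ and $n(s_iw)=n(w)$.
\end{prop}
\begin{proof}
Suppose first that $w\in\cs$. Join a point of $\ca$ to a point of $w\ca$ by a generic segment $z(\tau)$, $0\le\tau\le1$. It meets the root hyperplanes one at a time, at moments $\tau_1<\dots<\tau_l$, and so determines a reduced word $w=s_{i_1}\cdots s_{i_l}$. Put $w_j=s_{i_1}\cdots s_{i_j}$, $\tau_0=0$, $\tau_{l+1}=1$, and
\[
 \Theta_j=\{\beta\mid\beta(z(\tau_j))+m\tau_j>0\}\qquad(0\le j\le l+1).
\]
Then $\Theta_0=\Psi_0$ and $\Theta_{l+1}=w\Psi_m$. For $1\le j\le l$, the reflection $w_jw_{j-1}^{-1}$ fixes $z(\tau_j)$ and hence preserves $\Theta_j$. So the set $\Phi_j=w_j^{-1}\Theta_j=w_{j-1}^{-1}\Theta_j$ is $s_{i_j}$-stable, and $\partial_{i_j}\in\cb(\Phi_j,\Phi_j)$. Let $\Phi_0=\Psi_0$, $\Phi_{l+1}=\Psi_m$, and $g_j=P(\Phi_j,\Phi_{j+1})\in\cb(\Phi_j,\Phi_{j+1})$. Define
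\begin{equation}\label{bw}
 b_w=g_0\,\partial_{i_1}\,g_1\,\partial_{i_2}\cdots\partial_{i_l}\,g_l .
\end{equation}
By \eqref{mult}, $b_w\in\cb$, and (a) is clear. The coefficient at $w$ is that of $\partial_w$ multiplied by $\prod_jw_j(g_j)=\prod_jP(\Theta_j,\Theta_{j+1})$. For each $\beta$, the function $\beta(z(\tau))+m\tau$ is monotone in $\tau$. Hence $\Theta_0\setminus\Theta_{l+1}$ is the disjoint union of the sets $\Theta_j\setminus\Theta_{j+1}$, and the product equals $P(\Psi_0,w\Psi_m)$. This proves (b). Moreover, $\deg b_w\le\sum_j\deg g_j-l=\deg p_w$, which proves (c).

For $w\notin\cs$, we use induction on the length. Choose $i$ with $w^{-1}\ap_i\notin\Psi_m$. Then $s_iw<w$, and $\HN(w)$ is obtained from $\HN(s_iw)$ by adding the root $-w^{-1}\ap_i\notin\Sh$. Thus $n(s_iw)=n(w)$. The element $b_w:=\sigma_i^cb_{s_iw}$ of $\cb$ satisfies (a) and (c), and its coefficient at $w$ is nonzero. By Lemma~\ref{divis}, this coefficient is a polynomial multiple of $p_w$. Comparing degrees gives (b).
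\end{proof}

If $m=1$ and $w$ is the admissible element of $I$, then \eqref{bw} is the operator $b_I$ of the Introduction. Note also that in (d) we have $s_iw\in\HW^0$ whenever $w\in\HW^0$. Removing maximal elements of the support one by one, we obtain from Lemma~\ref{divis}:

\begin{cor}\label{expand}
Every $f\in\cb$ is uniquely written as $\sum_{w\in\HW}g_wb_w$ with $g_w\in S$. Each $w$ that occurs lies below an element of the support of $f$, and $\deg g_w-n(w)\le\deg f$. Likewise, $f^\natural$ is uniquely written as $\sum_{w\in\HW^0}g_wb_w^\natural$, and $\deg g_w-n(w)\le\deg f^\natural$.
\end{cor}

Now we evaluate at $\xi$. For $f\in\cb$, let $\ev(f)$ be the linear functional $g\mapsto(fg)(\xi)$ on $S$. Thus $\ev(f)=\sum_wf_w(\xi)\esi_w$, where $\esi_w(g)=g(w^{-1}\xi)$. Since $\ap_i(\xi)=c$,
\begin{equation}\label{inv}
 \ev(gf)=g(\xi)\ev(f)\quad(g\in S),\qquad \ev(\sigma_i^cf)=\ev(f)\quad(0\le i\le p).
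\end{equation}
The space $M=\ev(\cb)$ is a right $H_k$-module, filtered by
\[
 F_dM=\{\ev(f)\mid f\in\cb,\ \deg f\le d-mN\}.
\]
Let $M^\natural$ be the space of restrictions of these functionals to $S^W$, with the quotient filtration. Restriction identifies $M\Sigma_k$ with $M^\natural$ as filtered spaces, so that $\gr M^\natural=(\gr M)^W$.

\begin{thm}\label{basis}
The functionals $\ev(b_w)$ with $w\in\cs$ and $mN-n(w)\le d$ form a basis of $F_dM$. Those with $w\in\cs^0$ restrict to a basis of $F_dM^\natural$. Furthermore, $M=\bigoplus_{w\in\cs}\C\esi_w$.
\end{thm}
\begin{proof}
In both cases, the functionals span by Corollary~\ref{expand}, Eq.~\eqref{inv}, and property (d). If $w\in\cs$, then $\Psi_0\setminus w\Psi_m$ contains no simple roots, so $p_w(\xi)\ne0$. The points $w^{-1}\xi$ are distinct, and for $w\in\HW^0$ they lie in distinct $W$-orbits. Hence linear independence follows from (a) and (b).

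The $\esi_w$ are eigenvectors of $S$ with distinct characters. Therefore the $S$-module $M$ contains every $\esi_w$ that occurs in one of its elements, in particular all $\esi_w$ with $w\in\cs$. It remains to note that $\dim M=\#\cs$.
\end{proof}

\section{The dimension statistic, Shi arrangements, and Gordon's ring}\label{gordon}

We first identify $M$ with $L$. The passage between the rational and trigonometric algebras is standard, cf.\ \cite{Ch2}. The algebra $H_k$ acts on $\C[Q^\vee]$ as follows \cite{Ch1,Op}: the element $\sigma^k_{t_\lb v}$ $(v\in W)$ acts as $e^\lb v$, and $\eta\in V\subset S$ acts as the Cherednik operator
\[
 D_\eta=\partial_\eta-k\sum_{\ap\in\Delta^+}\frac{(\ap^\vee,\eta)}{1-e^{-\ap^\vee}}(1-s_\ap)+k(\rho^\vee,\eta).
\]
Putting $e^\lb=\exp(x_\lb)$, we extend this action by continuity to $\C[[x]]$. Then $D_\eta-y_\eta\in\C[[x]]\rtimes W$. As $L$ is a finite-dimensional quotient of $\C[[x]]$, it becomes an $H_k$-module, and $H_k^{\le d}$ and $A^{\le d}$ have the same image in $\mathrm{End}\,L$ for every $d$. In particular, $L$ is a simple $H_k$-module. On symbols, the correspondence is
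\begin{equation}\label{exp}
 e^\lb\mapsto\exp(x_\lb),\qquad \eta\mapsto y_\eta .
\end{equation}
The defining relations show that $H_k$ has an anti-involution fixing $S$ and all $\sigma_i^k$. It preserves the filtration, and we use it to regard $M$ as a left module.

\begin{lem}\label{ML}
The $H_k$-modules $M$ and $L$ are isomorphic.
\end{lem}
\begin{proof}
Put $\zeta=k\rho^\vee$. The value of any affine root at $\zeta$ is a nonzero integral multiple of $c$. Take $w\in\HW$ with $w\zeta\in\ca$. Then $\ap_i(w\zeta)\ge c=\ap_i(\xi)$ for $0\le i\le p$. Since a positive combination of the $\ap_i$ is constant, $w\zeta=\xi$. The $p+1$ positive roots $\ap_1,\dots,\ap_p,\ap_0+mh\delta$ take the value $k$ at $\zeta$. Their images under $w$ take the value $k$ at $\xi$, so these images are precisely the roots $\ap_i+m\delta$. Hence $w\in\cs$ and $\esi_w\in M$.

The functional $\esi_w$ is evaluation at $\zeta$. It is fixed by $\sigma_1^k,\dots,\sigma_p^k$, and $g\in S$ acts on it by $g(\zeta)$. The vector $1\in L$ has the same two properties. Let $U$ be the universal $H_k$-module generated by such a vector. It has a basis indexed by $\HW^0$, in which $S$ acts triangularly with the pairwise distinct characters $u\zeta$, $u\in\HW^0$. No proper submodule contains the weight $\zeta$, so $U$ has a unique simple quotient, namely $L$. Consequently, the submodule of $M$ generated by $\esi_w$ maps onto $L$. Since $\dim M=(mh+1)^p=\dim L$, we are done.
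\end{proof}

From now on, $M$ and $L$ are identified. Let $w_\circ$ be the longest element of $W$, and put
\[
 \partial=\partial_{w_\circ}=\pi^{-1}\sum_{v\in W}\sgn(v)\,v .
\]
Then $\partial\in\cb$, because $\Psi_0\subset v\Psi_m$ for all $v\in W$. Also, $\partial\sigma_i^k=-\partial$ for $1\le i\le p$. So for $m=1$ we may take $\mathbf v=\ev(\partial)$.

\begin{prop}\label{filtr}
If $m=1$, then $F_dM=\ev(\partial H_k^{\le d})=A^{\le d}\mathbf v$.
\end{prop}
\begin{proof}
Only the inclusion $F_dM\subset\ev(\partial H_k^{\le d})$ needs a proof. Let $f\in\cb$ and $\deg f\le d-N$. By \eqref{inv}, we may replace $f$ with $\Sigma_cf$. Since $1-\sigma_i^c=(1-c/\ap_i)(1-s_i)$, we then have $vf=f$ for all $v\in W$. We claim that any such $f$ lies in $\partial H_k^{\le d}$.

The support of $f$ is stable under left multiplication by $W$. So a maximal element of it has the form $w=w_\circ u$, where $u$ is minimal in $Wu$. The operator $\partial\sigma_u^k\in\cb$ is supported below $w$, and its coefficient $a$ at $w$ has degree $-N$. By Lemma~\ref{divis}, $a\in Sp_w$. But $\deg p_w\ge-N$, so $a$ is a nonzero constant multiple of $p_w$. By the same lemma, $f_w=ga$ for a polynomial $g$, and $\deg g\le d$. Now $f-\partial\, w_\circ(g)\,\sigma_u^k$ satisfies the same hypotheses as $f$, and its support generates a smaller lower set of $\HW$. The claim follows by induction.
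\end{proof}

\begin{thm}\label{main1}
For every simple Lie algebra $\g$,
\[
 \Cat_\g(1,t)=\sum_{I\in\AD}t^{\,N-\dim I},\qquad
 \Hilb(R_W;1,t)=\sum_{X}t^{\,N-n(X)} .
\]
Here $X$ ranges over the regions of the Shi arrangement $(m=1)$, and $n(X)$ is the number of its hyperplanes separating $X$ from $\ca$.
\end{thm}
\begin{proof}
By Proposition~\ref{filtr}, $\gr M=R_W\otimes\sgn$, graded by the degree in $y$. Hence $\gr M^\natural$ is the sign component of $R_W$. Apply Theorem~\ref{basis} and the bijections of (\ref{ideals}).
\end{proof}

\section{The generators of the diagonal ideal}\label{diagonal}

In this section $m$ is arbitrary. Let $\m\subset R$ be the ideal generated by all variables. Set
\[
 J^{(m)}=\bigcap_{\ap\in\Delta^+}(x_\ap,y_\ap)^m ,
\]
and let $C_m$ be the $\sgn^m$-isotypic component of $J^{(m)}/\m J^{(m)}$. Define $\Cat_\g^{(m)}(q,t)=\Hilb(C_m;q,t)$. The group $GL_2$ mixing $x$ and $y$ acts on $C_m$, so this polynomial is symmetric in $q$ and $t$.

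The trigonometric analogues of $J^{(m)}$ and $\m$ are the ideals
\[
 \tilde J=\bigcap_{\ap\in\Delta^+}(\ap,\,1-e^{\ap^\vee})^m,\qquad
 \tilde\m=(S_+,\ e^\lb-1\mid\lb\in Q^\vee)
\]
of $\tilde R$. The map \eqref{exp} identifies the completions of $\tilde R$ and $R$ at $\tilde\m$ and $\m$. Completion commutes with finite intersections of ideals. Hence
\begin{equation}\label{compl}
 \tilde J/\tilde\m\tilde J\simeq J^{(m)}/\m J^{(m)},
\end{equation}
compatibly with $W$ and with the degree in $y$. The next result is an algebraic version of the localization computation in \cite{Ki}.

\begin{prop}\label{symb}
The subspace $G=\gr(\cb^\natural)$ of $K[Q^\vee]$ equals $\pi^{-m}\tilde J$.
\end{prop}
\begin{proof}
For $\ap\in\Delta^+$, put $u_\ap=(1-e^{\ap^\vee})/\ap$ and $G_\ap=\sum_{j=0}^mu_\ap^j\tilde R=\ap^{-m}(\ap,1-e^{\ap^\vee})^m$.

1. We show that $G_\ap\subset G$. Since $\Psi_j\subset\Psi_{j+1}\cap s_i\Psi_{j+1}$, the space $\gr\cb(\Psi_j,\Psi_{j+1})$ contains $1$ and all $[\partial_i]$. It is a bimodule over $\tilde R\rtimes W$. Conjugating by $\HW$, we see that it contains $\bar\beta^{-1}(1-s_\beta)$ for every affine root $\beta$. Hence it contains
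\[
 \ap^{-1}(1-e^{\ap^\vee}s_\ap)-e^{\ap^\vee}\ap^{-1}(1-s_\ap)=u_\ap .
\]
By \eqref{mult}, $G_\ap\subset\gr\cb$. If $[f]\in K[Q^\vee]$, then $[f^\natural]=[f]$. Thus $G_\ap\subset G$.

2. By Corollary~\ref{expand}, $G$ is a free $S$-module with the triangular basis $[b_w^\natural]$, $w\in\HW^0$. Let $\lb=w(0)$. Then $\Psi_0\setminus w\Psi_0$ consists of all $\beta>0$ with $\beta(\lb)<0$, and such a root lies in $w\Psi_m$ if and only if $\beta(\lb)\ge-m$. Fix $\ap\in\Delta^+$, and let $n_\ap$ be the number of roots $\beta>0$ with $\beta(\lb)<0$ and $\bar\beta=\pm\ap$. These roots have the same linear part, say $\mu$, and their values at $\lb$ are $-1,\dots,-n_\ap$. It follows that the top coefficient of $[b_w^\natural]$ is a constant multiple of $\prod_\ap\ap^{-\min(m,n_\ap)}$. It also follows that the points $s_\beta(\lb)$, that is, $\lb+\mu^\vee,\dots,\lb+n_\ap\mu^\vee$, are smaller than $\lb$.

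3. Let $\q$ be a prime of height one in $S$. Suppose $\q=(\ap)$, and put $j=\min(m,n_\ap)$. The element $\ap^{-j}(1-e^{\mu^\vee})^je^\lb$ of $G_\ap$ is supported below $\lb$, and its top coefficient agrees with that of $[b_w^\natural]$ up to a unit of $S_\q$. By Step 1 and triangularity, these elements form a basis of $G_\q$. Hence $G_\q=(G_\ap)_\q=\pi^{-m}\tilde J_\q$. If $\q$ contains no root, the same argument with the elements $e^\lb$ gives $G_\q=\tilde R_\q=\pi^{-m}\tilde J_\q$.

4. As $G$ is free, $G=\bigcap_\q G_\q$. Similarly, $\tilde R=\bigcap_\q\tilde R_\q$. The sequence $\ap,\,1-e^{\ap^\vee}$ is regular, so $\tilde R/(\ap,1-e^{\ap^\vee})^m$ has a finite filtration by free $S/(\ap)$-modules. Therefore it embeds in its localization at $(\ap)$, and $\tilde J=\bigcap_\q\tilde J_\q$. Together with Step 3, this completes the proof.
\end{proof}

\begin{thm}\label{main2}
{\sf (i)} The images of the elements $\pi^m[b_w^\natural]$, $w\in\cs^0$, form a basis of $C_m$, and $\ev$ induces an isomorphism $C_m\simeq\gr M^\natural$ preserving the degree in $y$. Consequently,
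\[
 \Cat^{(m)}_\g(1,t)=\sum_Xt^{\,mN-n(X)},
\]
where $X$ ranges over the dominant regions of the $m$-Shi arrangement, and $n(X)$ is the number of its hyperplanes separating $X$ from $\ca$.

{\sf (ii)} An alternating polynomial vanishes in $R_W$ if and only if it lies in $\m J^{(1)}$. In particular, $\Cat_\g(q,t)=\Cat_\g^{(1)}(q,t)$.
\end{thm}
\begin{proof}
(i) By Corollary~\ref{expand}, $\ev$ induces a surjection $G\to\gr M^\natural$ raising degrees by $mN$. By \eqref{inv}, it kills $S_+G$ and $(w-1)G$ for all $w\in\HW$. The quotient of $G$ by these subspaces is the space of $W$-coinvariants of $G/\tilde\m G$. By Proposition~\ref{symb} and \eqref{compl}, multiplication by $\pi^m$ identifies this quotient with $C_m$. By Proposition~\ref{exist}(d), it is spanned by the $[b_w^\natural]$ with $w\in\cs^0$. These elements map to a basis of $\gr M^\natural$, by Theorem~\ref{basis}.

(ii) Let $m=1$, and write $\mathrm{Alt}=\sum_{v\in W}\sgn(v)v$. Take a homogeneous $r\in\tilde R$ and an element $\hat r\in H_k$ with symbol $r$. The part of $(\partial\hat r)^\natural$ of degree $\deg r-N$ is $\pi^{-1}\mathrm{Alt}(r)$. So the isomorphism of (i) takes the class of $\mathrm{Alt}(r)$ to the class of $\ev(\partial)\hat r\Sigma_k$. In $\gr L$, the latter is $\mathrm{Alt}(r^*)\mathbf v/\#W$, where $r^*$ is obtained from $r$ by $e^\lb\mapsto e^{-\lb}$. Since $\tilde R$ is dense in the completion of $R$, the natural maps from alternating polynomials to $C_1$ and to $R_W$ have the same kernel, up to the substitution $x\mapsto-x$. Both kernels are bigraded, so they are equal. Finally, every alternating polynomial lies in $J^{(1)}$, and the alternating polynomials map onto $C_1$ and onto the sign component of $R_W$.
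\end{proof}

\begin{ex}
For $\mathfrak{sl}_2$ and $m=1$, we have $\cs=\{1,s_0,s_1\}$, with operators $1,\partial_0,\partial_1$. The ideals $\varnothing$ and $\{\ap\}$ correspond to $1$ and $s_0$. They give the elements $\ap$ and $e^{\ap^\vee}-1$ of $\tilde J$, that is, the generators $y$ and $x$ of $J^{(1)}$.
\end{ex}

\section{A second statistic on $\AD$}\label{second}

The map \eqref{exp} does not respect the degree in $x$. We recover this degree in two steps.

\begin{lem}\label{sl2}
The subspaces $F_dM$ are graded subspaces of $L$. The component of $C_m$ of bidegree $(a,d)$ has the same dimension as the component of $\gr_dL^W$ coming from $L_j$, where $j=mN+a-d$.
\end{lem}
\begin{proof}
The map $\gr\cb\to\gr M$ is a surjection of right $\tilde R\rtimes W$-modules, and it kills $\tilde\m\gr\cb$ by \eqref{inv}. The subalgebra $\tilde R^W$ is central in $K[Q^\vee]\rtimes W$. Hence $\tilde\m^W$ annihilates $\gr M$, that is, $R^W_+$ annihilates $\gr L$. The operators $\mathsf e,\mathsf h,\mathsf f$ have orders $0,1,2$, and their symbols lie in $R_+^W$. Therefore they shift the filtration by at most $-1,0,1$, respectively. In particular, $F_dM$ is $\mathsf h$-stable, hence graded. We also obtain an action of $\mathfrak{sl}_2$ on $\gr L^W$, in which $\mathsf e,\mathsf h,\mathsf f$ have degrees $-1,0,1$.

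The space $C_m\simeq\gr L^W$ has a second action of this kind, coming from $GL_2$. Its semisimple element acts on bidegree $(a,d)$ by $a-d$. Its lowering operator is the derivation $\ce$ with $\ce x_\lb=y_\lb$ and $\ce y_\lb=0$. On $G$, this derivation is given by $\ce(ge^\lb)=\lb\,ge^\lb$, $g\in K$.

We claim that the two lowering operators coincide. Let $\Omega\in S^W$ be the quadratic form on $V$. If $f\in\cb$ and $f^\natural=\sum_\lb f_\lb t_\lb$, then
\[
 (\Omega f-f\Omega)^\natural=\sum_\lb\bigl(2\lb-(\lb,\lb)\bigr)f_\lb\,t_\lb,\qquad
 \ev(\Omega f-f\Omega)=\Omega(\xi)\ev(f)-\ev(f)\Omega .
\]
So $-\Omega$ shifts the filtration of $M^\natural$ by at most one, and induces $2\ce$ on $C_m$. On $L^W$, the element $\Omega$ acts as $\sum D_i^2$. The operator $\sum D_i^2+2\mathsf f$ has order at most one and preserves $L^W$. After multiplying it on both sides by the averaging idempotent of $W$, we see that its symbol of order one acts on $\gr L^W$ as an element of $R^W_+$, hence by zero. Thus $\mathsf f$ induces $\ce$, as claimed.

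For either action, the space is a direct sum of graded simple $\mathfrak{sl}_2$-modules. A summand occupying the degrees $d_0,\dots,d_1$ has weight $d_0+d_1-2d$ in degree $d$. The intervals $[d_0,d_1]$ are determined by the ranks of the powers of the lowering operator on the graded pieces. So the two actions have the same weights in each degree. It remains to recall that $L_j$ has weight $j-mN$.
\end{proof}

\begin{lem}\label{order}
A functional $\vp\in M$ lies in $L_{\ge j}$ if and only if it vanishes on all polynomials of degree less than $j$.
\end{lem}
\begin{proof}
Let $M^j$ be the set of $\vp\in M$ vanishing on $S_{<j}$. The operators $\sigma^k_{t_\lb}-1$ lower the degree of polynomials, and $L_{\ge j}$ is spanned by the images of $j$-fold products of the $e^\lb-1$. Hence $L_{\ge j}\subset M^j$. As $M^1\ne M$ and $\dim L_0=1$, we get $M^1=L_{\ge1}$.

Operators of order at most one raise the degree of polynomials by at most one. So the Dunkl operators take $M^j$ to $M^{j-1}$. Suppose the lowest nonzero component $\vp_i$ of some $\vp\in M^j$ has degree $i<j$. Since $L$ is simple, some homogeneous polynomial of degree $i$ in the Dunkl operators takes $\vp_i$ to $1$. It takes $\vp$ to an element of $M^{j-i}\subset L_{\ge1}$ with nonzero constant term, which is absurd.
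\end{proof}

Enumerate $\cs^0=\{w_1,w_2,\dots\}$ so that $n(w_1)\ge n(w_2)\ge\cdots$, and define
\[
 \nu(w_i)=\min\{\deg g\mid g\in S^W,\ \ (b_{w_i}g)(\xi)\ne0,\ \ (b_{w_l}g)(\xi)=0\ \text{ for all } l<i\}.
\]
Such polynomials $g$ exist by Theorem~\ref{basis}. For $m=1$, we write $\nu(I_w)=\nu(w)$.

\begin{thm}\label{main3}
For every simple Lie algebra $\g$ and every $m\ge1$,
\begin{gather*}
 \Cat_\g^{(m)}(q,t)=\sum_{w\in\cs^0}q^{\,\nu(w)-n(w)}\,t^{\,mN-n(w)},\\
 q^{mN}\Cat_\g^{(m)}(q,q^{-1})=\sum_{w\in\cs^0}q^{\,\nu(w)}=\prod_{i=1}^p\frac{1-q^{mh+e_i+1}}{1-q^{e_i+1}} .
\end{gather*}
In particular, $\Cat_\g(q,t)=\sum_{I\in\AD}q^{\,\nu(I)-\dim I}\,t^{\,N-\dim I}$.
\end{thm}
\begin{proof}
Let $\vp_i=\ev(b_{w_i})\Sigma_k\in L^W$. The inequality $\nu(w_i)\ge j$ means that the restriction of $\vp_i$ to $S^W_{<j}$ is a linear combination of the restrictions of $\vp_1,\dots,\vp_{i-1}$. By Theorem~\ref{basis}, an initial segment of the sequence $(\vp_i)$ is a basis of $F_dL^W$. Since $\Sigma_k$ does not raise degrees, Lemma~\ref{order} shows that the kernel of the restriction of $L^W$ to $S^W_{<j}$ is $L^W_{\ge j}$. Therefore
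\[
 \#\{w\in\cs^0\mid mN-n(w)\le d,\ \nu(w)\ge j\}=\dim(F_dL^W\cap L_{\ge j}).
\]
Thus the component of $\gr_dL^W$ coming from $L_j$ has dimension $\#\{w\mid mN-n(w)=d,\ \nu(w)=j\}$. Now apply Lemma~\ref{sl2}, Eq.~\eqref{beg}, and Theorem~\ref{main2}(ii).
\end{proof}

\begin{rem}
Suppose the elements with equal $n(w)$ are listed in order of increasing length. Then $\nu$ does not depend on the segments chosen in \eqref{bw}. Indeed, by Corollary~\ref{expand} and property (d), another choice only rescales $\vp_i$ and adds to it a combination of the $\vp_l$ with $w_l<w_i$ and $n(w_l)\ge n(w_i)$.
\end{rem}

\section{The generators of ideals and the character of $R_W$}\label{character}

In this section $m=1$. For $I\in\AD$, consider the graded $S$-module
\[
 \cn_I=\{g\colon W\to S\mid g(v)-g(s_\ap v)\in\ap S\ \text{ for all }v\in W,\ \ap\in\Delta^+\setminus I\},
\]
on which $W$ acts by right translations. If $\gamma\in\Gamma(I)$, then $I\setminus\gamma$ is an ideal and $\cn_{I\setminus\gamma}\subset\cn_I$. Set
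\[
 Q_I=\cn_I\Big/\Bigl(S_+\cn_I+\sum_{\gamma\in\Gamma(I)}\cn_{I\setminus\gamma}\Bigr).
\]
For instance, $Q_{\Delta^+}$ is the sign representation in degree $0$.

\begin{thm}\label{main4}
As a $W$-module graded by the degree in $y$, the ring $R_W$ is isomorphic to $\bigoplus_{I\in\AD}Q_I$.
\end{thm}

For $w\in\HW^0$, let $\cb_w$ consist of the elements of $\cb$ supported on the cosets $uW$ with $u\in\HW^0$, $u\le w$. Suppose $f\in\cb_w$ and $\deg f\le d-N$. Write the part of $f$ supported on $wW$ as $w\sum_{v\in W}\phi_v\,v$, where $\phi_v\in K$. Let $r_w(f)$ be the function on $W$ whose value at $v$ is the leading form of $\sgn(v)\pi\phi_v$ if this has degree $d$, and zero otherwise.

\begin{lem}\label{coset}
We have $r_w(f)\in\cn_{I_w}$. The elements $r_w(b_{wv})$, $v\in W$, each taken with $d=N-n(wv)$, form an $S$-basis of $\cn_{I_w}$. The element $r_w(b_{wv})$ is supported on $\{v'\le v\}$, and its value at $v$ is a nonzero constant multiple of the product of all $\ap\in\Delta^+\setminus I_w$ with $v^{-1}\ap>0$.
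\end{lem}
\begin{proof}
Put $I=I_w$. Expanding $f$ in the basis $\{\partial_u\}$ and using $\partial_{wv}=\partial_w\partial_v$, we get $\phi_v=\psi_v/\prod_{\gamma\in\HN(w)}\gamma$, where $\sum_v\psi_vv$ lies in the nil-Hecke ring of $W$. This ring equals $\mathrm{End}_{S^W}(S)$ and is spanned by $S\partial S$. Hence $\pi\psi_v\in S$ and $\pi(\psi_v+\psi_{s_\ap v})\in\ap S$ for all $\ap\in\Delta^+$.

Let $\gamma=j\delta-\ap\in\HN(w)$. The positive root $-w\gamma$ lies outside $wv\Psi_1$ if $j\ge2$ or $v^{-1}\ap<0$. By the definition of $\cb$, the polynomial $\pi\psi_v$ is divisible by the product of the corresponding factors $\gamma+c$. Dividing by the factors with $j\ge2$, which do not depend on $v$, we obtain polynomials $\chi_v$ of degree at most $d+\#I$. Their homogeneous components $\bar\chi_v$ of this degree satisfy
\[
 \bar\chi_v+\bar\chi_{s_\ap v}\in\ap S\quad(\ap\in\Delta^+),\qquad
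 \bar\chi_v\in\ap S\quad(\ap\in I,\ v^{-1}\ap<0).
\]
For $\ap\in I$, the second condition applies to one of $v$, $s_\ap v$. So $\ap$ divides every $\bar\chi_v$. Up to a common sign, $r_w(f)(v)=\sgn(v)\bar\chi_v/\prod_{\ap\in I}\ap$. Thus $r_w(f)\in\cn_I$.

The set $\HN(wv)\cap\Sh$ consists of the roots $\mu\in\Delta^+$ with $v\mu<0$, and the roots $\delta-\mu$ with $\mu\in\Delta^+$ and $v\mu\in I$. So the assertions on the support and top value of $r_w(b_{wv})$ follow from Proposition~\ref{exist} and \eqref{lead}. If $v$ is maximal in the support of some $g\in\cn_I$, then $g(s_\ap v)=0$ whenever $v^{-1}\ap>0$. Hence $g(v)$ is divisible by the stated product, and our elements form a basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main4}]
Let $w\in\HW^0$ and $v\in W$. Each root $w^{-1}\ap_i$ is either positive or of the form $\ap-j\delta$ with $\ap\in\Delta^+$, $j\ge1$. By \eqref{gens}, it follows that
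\begin{equation}\label{wv}
 wv\in\cs\iff w\text{ is admissible and }v^{-1}\gamma>0\text{ for all }\gamma\in\Gamma(I_w).
\end{equation}
Refine the Bruhat order on $\HW^0$ to a total order. Let $M_w$ be the span of those $\esi_u\in M$ for which $uW$ is $wW$ or an earlier coset, and let $M_w^-$ be the span for the earlier cosets only. These subspaces are $W$-stable, and are spanned by the corresponding $\ev(b_u)$. Hence $\gr M$ is isomorphic to the sum of the graded $W$-modules $T_w=\gr(M_w/M_w^-)$ over admissible $w$, and $T_w$ has a basis indexed by $wW\cap\cs$.

Fix an admissible $w$, and let $I=I_w$. Send $r_w(f)\in\cn_I$ to the class of $\ev(f)$ in degree $d$ of $T_w$. This is well defined. Indeed, if $r_w(f)=0$, then by Lemma~\ref{coset} all terms $g_{wv}b_{wv}$ in the expansion of $f$ have degree less than $d-N$, and the other terms evaluate into $M_w^-$. We obtain a surjection of graded $W$-modules $\cn_I\otimes\sgn\to T_w$. By \eqref{inv}, it kills $S_+\cn_I$.

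Let $\gamma\in\Gamma(I)$ and $w(\gamma-\delta)=\ap_i$. Then $w'=s_iw$ lies in $\HW^0$, and $I_{w'}=I\setminus\gamma$. For $f\in\cb_{w'}$, we have $\sigma_i^cf\in\cb_w$ and $r_w(\sigma_i^cf)=r_{w'}(f)$, whereas $\ev(\sigma_i^cf)=\ev(f)\in M_w^-$. So our surjection kills $\cn_{I\setminus\gamma}$, and it factors through $Q_I\otimes\sgn$.

If $v^{-1}\gamma<0$, then the basis element $r_w(b_{wv})$ of $\cn_I$ can be replaced by $r_{w'}(b_{w'v})\in\cn_{I\setminus\gamma}$, whose top value is proportional. By \eqref{wv}, this gives $\dim Q_I\le\#(wW\cap\cs)=\dim T_w$. Hence $Q_I\otimes\sgn\simeq T_w$. Since $\gr M=R_W\otimes\sgn$, the theorem follows.
\end{proof}

Let $e_1(I),\dots,e_p(I)$ be the partition dual to the height distribution of $\Delta^+\setminus I$, padded with zeros. Equivalently,
\begin{equation}\label{expo}
 \sum_{i=1}^pt^{e_i(I)}=p+\sum_{\ap\in\Delta^+\setminus I}(t^{\hot\ap}-t^{\hot\ap-1}).
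\end{equation}
Let $\mathcal D_I\subset S\otimes V$ be the module of polynomial vector fields tangent to all hyperplanes $\ap=0$, $\ap\in\Delta^+\setminus I$. By the theorem of Abe, Barakat, Cuntz, Hoge, and Terao \cite{ABCHT}, $\mathcal D_I$ is a free $S$-module with generators of degrees $e_i(I)$.

\begin{thm}\label{hooks}
The multiset $\{e_i(I)\}$ contains the multiset $\{\hot\gamma-1\mid\gamma\in\Gamma(I)\}$. If $E(I)$ denotes the complement, then
\[
 \sum_{j=0}^pz^j\,\Hilb\bigl(\Hom_W(\wedge^jV,R_W);1,t\bigr)=
 \sum_{I\in\AD}\ \prod_{\gamma\in\Gamma(I)}z\,t^{\hot\gamma-1}\prod_{e\in E(I)}(1+z\,t^e).
\]
\end{thm}
\begin{proof}
Matrix coefficients identify $\Hom_W(\wedge^jV,\cn_I)$ with the set of $\vartheta\in S\otimes\wedge^jV$ such that $\vartheta-(1\otimes s_\ap)\vartheta$ is divisible by $\ap$ for all $\ap\in\Delta^+\setminus I$. Equivalently, the contraction of $\vartheta$ with $\ap$ is divisible by $\ap$. This module contains the free module $\wedge^j_S\mathcal D_I$ and agrees with it at all primes of height one. Hence the two are equal. Put $\bar{\mathcal D}=\mathcal D_I/S_+\mathcal D_I$, and let $Y_\gamma\subset\bar{\mathcal D}$ be the image of $\mathcal D_{I\setminus\gamma}$. Then
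\[
 \Hom_W(\wedge^jV,Q_I)=\wedge^j\bar{\mathcal D}\Big/\sum_{\gamma\in\Gamma(I)}\wedge^jY_\gamma .
\]
The quotient $\mathcal D_I/\mathcal D_{I\setminus\gamma}$ embeds in $S/(\gamma)$, and by \eqref{expo} its Hilbert series is $t^{\hot\gamma-1}/(1-t)^{p-1}$. So it is cyclic, with a generator of degree $\hot\gamma-1$. The map $\mathcal D_I\to\bigoplus_\gamma\mathcal D_I/\mathcal D_{I\setminus\gamma}$ has kernel $\mathcal D_{I\setminus\Gamma(I)}$. Comparing Hilbert series by \eqref{expo} once more, we see that it is onto.

Consequently, there is a graded decomposition $\bar{\mathcal D}=U\oplus\bigoplus_\gamma\C\vartheta_\gamma$ such that $\deg\vartheta_\gamma=\hot\gamma-1$ and $Y_\gamma=U\oplus\bigoplus_{\gamma'\ne\gamma}\C\vartheta_{\gamma'}$. The degrees of $U$ form $E(I)$. The quotient of $\wedge\bar{\mathcal D}$ by the sum of the $\wedge Y_\gamma$ is $\wedge U$ multiplied by the product of all $\vartheta_\gamma$. It remains to apply Theorem~\ref{main4}.
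\end{proof}

\begin{rem}
The coefficient of $z^p$ in Theorem~\ref{hooks} is \eqref{area}. At $t=1$, the right-hand side becomes $(1+z)^p\,\mathrm{Nar}_\g(z/(1+z))$, where $\mathrm{Nar}_\g(u)=\sum_Iu^{\#\Gamma(I)}$ is the Narayana polynomial of \cite{Pa}. So the theorem is a graded form of the known relation between Narayana numbers and multiplicities of exterior powers, for which see \cite{ARR}.
\end{rem}

\section{Towards a combinatorial rule}\label{towards}

Since $\Cat_\g(q,t)$ is symmetric, our results impose a kind of duality on the dimensions of ideals.

\begin{cor}\label{sharp}
There is an involution $I\mapsto I^\sharp$ on $\AD$ such that $\Cat_\g(q,t)=\sum_Iq^{N-\dim I^\sharp}t^{N-\dim I}$. In particular,
\[
 \sum_{I\in\AD}q^{\,N+\dim I-\dim I^\sharp}=\prod_{i=1}^p\frac{1-q^{h+e_i+1}}{1-q^{e_i+1}} .
\]
\end{cor}
\begin{proof}
Let $\AD_{a,d}$ be the set of ideals contributing $q^at^d$ in Theorem~\ref{main3}. Then $\#\AD_{a,d}=\#\AD_{d,a}$. Match these two sets if $a\ne d$, and fix the elements of $\AD_{a,a}$.
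\end{proof}

The statistic $\nu$ is uniform and effective, but it is computed by Gaussian elimination. We do not know how to read it, or an involution as in Corollary~\ref{sharp}, directly from the root poset. Any such rule must involve a choice. For $\mathfrak{sl}_3$, we have $\Cat_\g(q,t)=q^3+q^2t+qt+qt^2+t^3$. The two ideals of dimension $2$ must contribute $q^2t$ and $qt$, although a diagram automorphism interchanges them.

Finally, our theorems concern Gordon's ring and the ideals $J^{(m)}$. The polynomials of \cite{St} are defined by the ordinary powers of the ideal generated by the alternating polynomials, and we do not claim that they agree with ours in general. For $m=1$, Stump's space maps onto the sign component of $R_W$. Therefore Theorem~\ref{main1} shows that, for each $\g$, his form of \eqref{area} holds if and only if that space has dimension $\#\AD$.

\end{document}
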